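\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IC}{IC}
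\DeclareMathOperator{\tr}{tr}

\title[The birational Shafarevich conjecture]{The birational Shafarevich conjecture for ramified covers of semi-abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the birational Shafarevich conjecture for varieties of maximal Albanese dimension for which the Albanese image, or one component of the branch divisor, is of general type. Over a number field, those of given dimension and bounded volume which are birational to a variety with good reduction at each prime outside a finite set form finitely many birational classes. We first establish a non-density criterion which requires neither big monodromy nor integral points. The criterion also covers open varieties, and we apply it to arbitrary smooth projective $n$-folds marked with $n+1$ transversal, numerically proportional ample divisors.
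\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Faltings \cite{Fa1} proved Shafarevich's conjecture that, over a given number field, only finitely many curves of a given genus $g\geq2$ have good reduction outside a given finite set of primes. One expects the same for varieties of general type of given dimension and bounded volume. In higher dimension it is natural to count birational classes, and to allow a different birational model at each prime. We call this statement the \emph{birational Shafarevich conjecture}.

Let $K$ be a number field and $X$ a smooth projective variety over $K$. We say that $X$ has \emph{birationally good reduction} at a finite place $v$ if, over the maximal unramified extension of $K_v$, it is birational to the generic fiber of a smooth proper scheme. We call $X$ \emph{nondegenerate} if its Albanese map is generically finite onto its image, and either this image or some component of the branch divisor is of general type (cf.\,Definition \ref{nondeg}). Examples are the varieties of general type and maximal Albanese dimension whose Albanese variety is geometrically simple. We prove the following:

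\begin{thm}[see Theorem \ref{family} for open varieties]\label{intromain}
Let $K$ be a number field, $S$ a finite set of finite places of $K$, and $n$, $N$ positive integers. The nondegenerate varieties of general type over $K$, of dimension $n$ and volume at most $N$, which have birationally good reduction outside $S$ form finitely many $K$-birational classes.
\end{thm}

The closest earlier results are due to Lawrence and Sawin \cite{LS}, for smooth hypersurfaces in an abelian variety of dimension at least $4$, and to Kr\"amer and Maculan \cite{KM1}, \cite{KM2}, for very irregular varieties and for varieties with globally generated cotangent bundle, under numerical conditions. In those works the Albanese map is unramified, and the varieties define integral points of a Hilbert scheme. Theorem \ref{intromain} allows ramified covers of abelian varieties and has no numerical hypothesis. No polarization is required to extend to the models.

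For an open variety the Albanese variety is semi-abelian, and good reduction no longer confines it to a finite set. We treat this case as well. It shows that the Shafarevich conjecture holds for \emph{all} smooth projective $n$-folds, once they are marked with $n+1$ transversal, numerically proportional ample divisors (cf.\,Corollary \ref{marked}). We do not treat varieties whose Albanese image and branch components all have infinite stabilizers.

Our proof rests on the following criterion, in which $L_\chi$ is the rank one local system attached to a character $\chi$.

\begin{thm}[cf.\,Theorem \ref{criterion} for the precise statement]\label{introtool}
Let $W\to B$ be a smooth family over $K$ with a morphism from $W$ to a semi-abelian variety $G$. Suppose that, at a Zariski dense set of points of $B(K)$, the covers of the fibers induced by multiplication on $G$ have cohomologically good reduction. Then only finitely many simple factors occur in the monodromy of $H^i_c(W_b,L_\chi)$, as $\chi$ runs over the general torsion characters of $\pi_1(G)$.
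\end{thm}

We prove it by the method of Lawrence and Venkatesh \cite{LV}. The ideas of twisting by characters with long Frobenius orbits, and of detecting translates of constant families by generic twists, come from \cite{LS}. Unlike those papers, we never determine a monodromy group. Shimizu's $p$-adic monodromy theorem \cite{Sh} takes the place of integrality. To deduce Theorem \ref{intromain}, we use the theory of perverse sheaves on semi-abelian varieties \cite{GL}, \cite{Kr}, \cite{BW}, \cite{LMW}.

The paper is organized as follows. Section \ref{secLV} contains the $p$-adic argument, and Section \ref{sectwist} the proof of Theorem \ref{introtool}. Section \ref{secshaf} proves finiteness in an arbitrary family. Section \ref{secapp} deduces Theorem \ref{intromain} and the application to marked varieties.

\section{Points with good Galois representations}\label{secLV}

In this section, we show that points with good Galois representations are not Zariski dense when the decomposition groups have few orbits on the simple factors of the monodromy (cf.\,Proposition \ref{LV}).

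Throughout the paper, $K\subset\C$ is a number field with absolute Galois group $G_K$ and decomposition groups $G_v$. The word ``dense'' refers to the Zariski topology. The \emph{monodromy algebra} of a local system is the Lie algebra of the Zariski closure of its monodromy group.

\begin{dfn}\label{good}
\begin{enumerate}
\item A \emph{good pair} over a scheme is a smooth proper scheme together with a relative simple normal crossings divisor. Its \emph{interior} is the complement of the divisor. A variety over $K_v^{\mathrm{nr}}$ has \emph{good reduction} if it is the generic fiber of the interior of a good pair over the valuation ring.
\item A collection $(M_\ell)_\ell$ of $\ell$-adic representations of $G_K$ is \emph{good outside $S$} if, for each $v\notin S$, the representation $M_\ell$ is unramified at $v$ when $v\nmid\ell$ and crystalline at $v$ when $v\mid\ell$.
\end{enumerate}
\end{dfn}

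The compactly supported cohomology of a variety with good reduction satisfies these local conditions (cf.\,\cite{Fa2}).

Let $B$ be a smooth geometrically connected variety over $K$. Let $f:Y\to B$ be smooth and projective, with fibers of dimension at most $w$, where $w\geq1$. Write $H=\bigoplus_kR^kf_*\Q$, and let $\g\subset\bigoplus_k\End(R^kf_*\Q)$ be its monodromy algebra. By \cite{De}, $\g$ is semisimple and is a variation of Hodge structure of weight $0$. Its Hodge filtration jumps only in $[-w,w]$. The $\ell$-adic realization $\g_\ell$ is stable under $\pi_1^{\text{\'et}}(B)$. The de Rham realization $\g_{\mathrm{dR}}$, the Lie algebra of the differential Galois group, is defined over $K$.

\begin{lem}\label{compare}
For $x\in B(K)$, the $p$-adic comparison isomorphism identifies $\g_{p,x}\otimes B_{\mathrm{dR}}$ with $\g_{\mathrm{dR},x}\otimes B_{\mathrm{dR}}$.
\end{lem}

\begin{proof}
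After passing to a finite \'etale cover, the monodromy group has connected Zariski closure. Since $H$ is self-dual, $\g$ is then the annihilator of the monodromy invariants in the tensor powers $H^{\otimes k}$. By the global invariant cycle theorem \cite{De}, in each realization these invariants are the classes restricted to $Y_x^k$ from a smooth compactification of the $k$-th fiber power of $Y$. Restriction commutes with the comparison isomorphism.
\end{proof}

For the rest of this section, we fix a nonzero $\Q$-local system of ideals $\h\subset\g$ such that every $\h_\ell$ is stable under $\pi_1^{\text{\'et}}(B)$. We also fix $\Sigma\subset B(K)$ and a finite set $S$ such that $(\h_{\ell,x})_\ell$ is good outside $S$ for all $x\in\Sigma$. Enlarging $S$, we may assume that a compactification $\overline B$ of $B$ extends to a good pair over $O_{K,S}$, and that $f$ extends to a smooth projective family over its interior. Let $p$ be a prime which splits completely in $K$ and lies below no place of $S$.

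\begin{lem}\label{disc}
\begin{enumerate}
\item The representations $\h_{p,x}$, for $x\in\Sigma$, have finitely many semisimplifications.
\item Suppose that $\Sigma$ is dense. After replacing $\Sigma$ by a dense subset, there exist for each $v\mid p$:
\begin{itemize}
\item a closed polydisc $\Omega_v$ over $K_v=\Q_p$, a map $\Omega_v\to\overline B$ which is \'etale over $B$, and lifts $\tilde x\in\Omega_v(\Q_p)$ of the points $x\in\Sigma$;
\item a Lie algebra $\dd_v$ with an automorphism $\varphi$ and an analytic family of filtrations $(F_y)_{y\in\Omega_v}$,
\end{itemize}
such that $\Dc(\h_{p,x}|_{G_v})\cong(\dd_v,\varphi,F_{\tilde x})$. Over $B$, the constant bundle $\dd_v$, with its connection and filtration, is an ideal of the pull-back of $\g_{\mathrm{dR}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x\in\Sigma$, $v\notin S$, and $v\nmid\ell$. Let $t_1,\dots,t_k$ be equations of the boundary components through the reduction of $x$, and $N_1,\dots,N_k$ the logarithms of the unipotent parts of the local monodromies of $\h$. By Abhyankar's lemma, an open subgroup of the inertia group at $v$ acts on $\h_{\ell,x}$ through the exponential of $\sum_iv(t_i(x))N_i$. Hence this sum is zero. The monodromy weight filtration is constant on the open cone spanned by the $N_i$, and each $N_i$ lowers it by $2$ \cite{CK}. Therefore all $N_i$ vanish. So these local monodromies have finite order, dividing an integer $e$ independent of $x$ and $v$.

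Take $\ell=p$. It follows that $\h_{p,x}|_{G_v}$ depends only on the reduction of $x$ and on the classes of the $t_i(x)$ modulo $e$-th powers. Thus each Frobenius trace takes finitely many values. A semisimple representation of given dimension, unramified outside a given finite set, is determined by its traces at a fixed finite set of places \cite{Fa1}. This proves assertion 1.

For assertion 2, choose a sequence in $\Sigma$ which has only finitely many terms in each proper closed subset. Passing to a subsequence, we may assume that it converges to a point $\xi\in\overline B(K_v)$ for each $v\mid p$. The local monodromies at $\xi$ have order dividing $e$, by the first paragraph. Let $t_i$ now be equations of the boundary at $\xi$. We may assume that the class of $t_i(x)$ modulo $e$-th powers is a constant $c_i$. The sequence then lifts to a convergent sequence on the smooth cover $t_i=c_iy_i^e$, and $\h_p$ extends to a local system near its limit.

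This local system is de Rham by \cite{LZ}. By \cite{Sh}, a de Rham local system is horizontal semistable near any classical point, after a finite extension of the ground field. Hence, on a small polydisc, parallel transport identifies the modules $D_{\mathrm{pst}}$ of the fibers, compatibly with Frobenius and the Galois action. Taking Galois invariants gives $(\dd_v,\varphi)$. The last assertion follows from the relative de Rham comparison theorem \cite{Sc} and Lemma \ref{compare}.
\end{proof}

Let $J$ be the set of simple ideals of $\h\otimes\Qp$, and suppose that they have dimension at most $\delta$. Each $x\in\Sigma$ defines an action of $G_K$ on $J$. We put
\[
h(x)=\sum_{v\mid p}\dim\bigl(\Dc(\h_{p,x}|_{G_v})/F^0\bigr),\qquad o(x)=\sum_{v\mid p}\#(G_v\backslash J).
\]

\begin{prop}\label{LV}
Put $C=(w+1)(\delta+\delta^2+[K:\Q]\dim B)$. If $h(x)>C\,o(x)$ for every $x\in\Sigma$, then $\Sigma$ is not dense in $B$.
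\end{prop}

\begin{proof}
Suppose that $\Sigma$ is dense. We replace $\Sigma$ by dense subsets whenever needed, apply Lemma \ref{disc}, and extend scalars to $\Qp$. By Hermite--Minkowski, we may assume that the action on $J$ is independent of $x$. Write $o_v=\#(G_v\backslash J)$. Applying $\Dc$ to the centroid $\Qp^{\,J}$ of $\h_{p,x}$ shows that $\varphi$ has $o_v$ orbits on the simple ideals of $\dd_v$.

Let $\cF_v$ be the orbit of one filtration $F_{\tilde x}$ under the inner automorphisms of $\dd_v$. It is a flag variety, and $\sum_v\dim\cF_v=h(x)$. Fix an isomorphism $\Qp\cong\C$. The Taylor series of $y\mapsto F_y$ at a point $\tilde x$ is that of the complex period map of $B\otimes_{K,v}\C$, projected to the factors in $\dd_v$. In particular, we obtain an analytic map $\Phi_v:\Omega_v\to\cF_v$.

For $x\in\Sigma$, choose a minimal $G_K$-stable parabolic subalgebra $\qq_x\subset\h_{p,x}$. Let $\uu_x$ be its nilradical, and $\lv_x=\qq_x/\uu_x=\bigoplus_{j\in J}\lv_{x,j}$. No proper parabolic subalgebra of $\lv_x$ is $G_K$-stable, so $\lv_x$ is a semisimple representation by the Borel--Tits theorem. Each $\lv_{x,j}$ is then a semisimple subquotient of $\h_{p,x}$ for the stabilizer of $j$. By Lemma \ref{disc}.1, we may assume that $\lv_x$, with its decomposition, is isomorphic to a fixed $\lv$. We may also fix the numbers
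\[
u_v=\dim\bigl(\Dc(\uu_x|_{G_v})/F^0\bigr),\qquad u'_v=\dim F^1\Dc(\uu_x|_{G_v}).
\]

Let $\mathcal Z_v$ be the constructible set of those $F\in\cF_v$ for which $\dd_v$ has a $\varphi$-stable parabolic subalgebra $\qq$, with nilradical $\uu$, such that $\dim\uu/F^0\uu=u_v$ and $(\qq/\uu,\varphi,F)\cong\Dc(\lv|_{G_v})$ compatibly with the decompositions. It contains $\Phi_v(\tilde x)$ for all $x\in\Sigma$.

Both $\qq$ and a $\varphi$-equivariant isomorphism are determined by one factor in each $\varphi$-orbit. So they depend on at most $\delta o_v$ and $\delta^2o_v$ parameters, respectively. The parabolic group of $\qq$ has finitely many orbits on $\cF_v$. Within one orbit, the filtrations inducing a given filtration on $\qq/\uu$ form a single orbit of the unipotent radical, because any two parabolic subgroups share a maximal torus. This orbit has dimension $u_v$. Hence
\begin{equation}\label{dimZ}
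\dim\mathcal Z_v\leq(\delta+\delta^2)o_v+u_v .
\end{equation}

The representation $\uu_x$ is pure of weight $0$. Thus $\det\mathrm{Ind}_K^{\Q}\uu_x$ is a de Rham character of $G_\Q$ of weight $0$, and so it has finite order. Consequently the Hodge--Tate weights of $\uu_x$ at all $v\mid p$ add up to $0$. They lie in $[-w,w]$, so $\sum u_v\leq w\sum u_v'$. The Killing form identifies $\h_{p,x}/\qq_x$ with the dual of $\uu_x$. Hence
\[
h(x)\geq\sum_v(u_v+u'_v)\geq\frac{w+1}{w}\sum_vu_v .
\]
Together with \eqref{dimZ}, this gives
\[
\sum_{v\mid p}\operatorname{codim}\mathcal Z_v\geq\frac{h(x)}{w+1}-(\delta+\delta^2)o(x)>[K:\Q]\dim B .
\]
So, for some $v$, the closure $\mathcal Z$ of $\mathcal Z_v$ has codimension greater than $\dim B$.

The affinoid $\Phi_v^{-1}(\mathcal Z)$ has finitely many irreducible components. One of them, say $\Psi$, contains the lifts of a dense subset of $\Sigma$. Let $\tilde x$ be one of these lifts. The Ax--Schanuel theorem \cite[Theorem 1.1]{BT} states in particular that, if a subvariety of the flag variety of the monodromy group has codimension greater than $\dim B$, then each component of its preimage under the complex period map lies in a proper subvariety of $B$. Hence a nonzero algebraic function vanishes on the formal germ of $\Phi_v^{-1}(\mathcal Z)$ at $\tilde x$. It then vanishes on $\Psi$, which is a contradiction.
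\end{proof}

\section{Monodromy of twisted cohomology}\label{sectwist}

In this section, we prove Theorem \ref{introtool}. We show that infinitely many monodromy factors would produce the long orbits required in Proposition \ref{LV}.

For a semi-abelian variety $G$, write $\Char(G)=\mathrm{Hom}(\pi_1(G(\C)),\C^\times)$. It is a torus defined over $\Q$. We write $L_\chi$ both for the local system attached to $\chi\in\Char(G)$ and for its pull-backs.

Let $B$ be as in Section \ref{secLV}. Let $W\to B$ be smooth and quasi-projective, $V\subset W$ a dense open subset, and $W\to G$ a $K$-morphism to a semi-abelian variety. Shrinking $B$, we assume that $V$ and $W$ are interiors of good pairs over $B$. Fix $i\geq 0$, and let $M_\chi$ be the local system on $B(\C)$ with fibers
\[
\mathrm{Im}\bigl(H^i_c(V_b,L_\chi)\to H^i_c(W_b,L_\chi)\bigr).
\]
Choose $\delta$ with $\dim\End(M_\chi)\leq\delta$ for all $\chi$. For a prime $m$, let $V_m\subset W_m$ be the pull-backs of $[m]:G\to G$. The local system $M(m)$ with fibers $\mathrm{Im}(H^i_c(V_{m,b},\Q)\to H^i_c(W_{m,b},\Q))$ has complexification $\bigoplus_{\chi^m=1}M_\chi$, and it has $\ell$-adic realizations $M(m)_\ell$.

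For a torsion character $\chi$, let $E_\chi$ be the graded object of $M_\chi$ for the weight filtration. It is the semisimplification of $M_\chi$, and its monodromy algebra is semisimple. Since $\pi_1(B(\C))$ is finitely generated and the dimensions are bounded, a single subgroup $\Gamma_1$ of finite index acts on all these algebras by inner automorphisms. A \emph{factor} of $E_\chi$ is the isomorphism class, as a $\Gamma_1$-module, of a simple ideal of its monodromy algebra.

\begin{thm}\label{criterion}
Let $\Sigma\subset B(K)$ be dense. Suppose that, for every prime $m$, there is a finite set $S_m$ such that $(M(m)_{\ell,x})_\ell$ is good outside $S_m$ for all $x\in\Sigma$. Then there is a dense open subset $\Omega\subset\Char(G)$ such that the $E_\chi$, for $\chi\in\Omega$ torsion, have only finitely many factors in total.
\end{thm}

\begin{proof}
Assume the contrary. Then $g=\dim\Char(G)$ is positive. We shall use that a hypersurface of bounded degree in $\Char(G)$ contains $O(m^{g-1})$ points of order dividing $m$.

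\emph{Step 1: the constituents in a family.}
Cohomology with coefficients in the universal rank one local system is finitely generated over $\Q[\pi_1(G)]$. So, over a dense open subset $\Omega$ defined over $\Q$, the $M_\chi$ are the fibers of an algebraic family of representations. Shrinking $\Omega$, we find a connected finite \'etale cover $\tilde\Omega\to\Omega_{\overline\Q}$ and algebraic families $(\rho_{a,z})_{z\in\tilde\Omega}$ of irreducible $\Gamma_1$-modules which are the constituents of $\End(M_\chi)$, where $\chi$ is the image of $z$.

Call the index $a$ \emph{fixed} if the character of $\rho_{a,z}$ is independent of $z$, and \emph{moving} otherwise. The fixed constituents form a finite set of modules, stable under $\Aut(\C)$. Shrinking $\Omega$ again, we may assume that no moving $\rho_{a,z}$ is isomorphic to a fixed one. We may also assume that the existence of an invariant simple Lie algebra structure on $\rho_{a,z}$ is independent of $z$, since this is a constructible condition.

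For a moving $a$ and any $a'$, the condition $\rho_{a,z}\cong\rho_{a',z'}$ forces a nontrivial equality of traces on $\tilde\Omega\times\tilde\Omega$. Hence there is a nonzero Laurent polynomial $P(\chi,\chi')$ over $\Q$ which vanishes if $\chi\notin\Omega$, if $\chi'\notin\Omega$, or if $\End(M_\chi)$ and $\End(M_{\chi'})$ share a moving constituent. Let $R$ be its number of monomials.

\emph{Step 2: many factors are not unitary.}
By assumption, some torsion $\chi_0\in\Omega$ has a moving factor. Its Galois conjugates are moving factors for the conjugates of $\chi_0$. Its traces are integers in a number field. If all their conjugates were bounded, there would be finitely many traces, and the image would be finite by Burnside's theorem. So we may choose $\chi_0$, a point $z_0$ above it, a moving factor $\rho_{a,z_0}$, and $\gamma\in\Gamma_1$ with
\[
|\tr\rho_{a,z_0}(\gamma)|>\dim\rho_{a,z_0}.
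\]
This inequality persists for $z$ near $z_0$. For such $z$, the module $\rho_{a,z}$ is a simple Lie algebra on which $\Gamma_1$ acts irreducibly with infinite image. The Zariski closure of this image therefore contains the inner automorphisms. So, if the image $\chi$ of $z$ is torsion, then $\rho_{a,z}$ is a factor of $E_\chi$. Its Hodge filtration is nontrivial, since a factor of type $(0,0)$ is unitary.

Torsion points equidistribute in the group of unitary characters. Hence there is $\eta>0$ with the following property. For every large prime $m$, at least $\eta m^g$ characters $\chi$ of order $m$ satisfy $P(\chi,\cdot)\not\equiv0$ and have a moving factor with nontrivial Hodge filtration.

\emph{Step 3: the choice of $m$ and $p$.}
Let $C$ be the constant of Proposition \ref{LV}, where $w\geq1$ bounds the relative dimension of $W$. Choose an integer $c>2C[K:\Q]\delta/\eta$. Choose a prime $p_0$ which splits completely in $K$ and above which $G$ extends to a semi-abelian scheme of constant toric rank. For all large primes $m$, each Frobenius element $\sigma$ above $p_0$ satisfies:
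\begin{equation}\label{frob}
\sigma^t-1\ \text{ is invertible on } G[m]\ \text{ for }1\leq t\leq c!\,R^2.
\end{equation}
Indeed, it suffices that $m$ divides none of the corresponding numbers of points of the reductions of $G$. Fix a large $m$. By Chebotarev's theorem, \eqref{frob} holds at all places above infinitely many completely split primes $p$. We take $p$ large, depending on $m$, and fix $\Qp\cong\C$.

After shrinking $B$, choose a $G[m]$-equivariant projective good compactification of $W_m$. Let $Y\to B$ be the disjoint union of its closed strata, and let $H$ and $\g$ be as in Section \ref{secLV}. By the weight spectral sequence, $E=\bigoplus_{\chi^m=1}E_\chi$ is a $G[m]$-equivariant subquotient of $H$. This is compatible with the comparison isomorphisms, which are functorial for arbitrary varieties (cf.\,\cite{Be}).

For a simple ideal $j$ of $\g_\C$, let $N(j)$ be the number of $\chi$ with $\chi^m=1$ such that $j$ acts nontrivially on $E_\chi$; equivalently, such that $j$ is a constituent of $\End(E_\chi)$. A fixed factor has $N(j)=m^g-O(m^{g-1})$. A moving factor of $E_\chi$ with $P(\chi,\cdot)\not\equiv0$ has $N(j)=O(m^{g-1})$.

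For $1\leq N\leq m^g/2$, let $\h_N$ be the sum of the ideals $j$ with $N(j)=N$. It is defined over $\Q$. Its realizations are stable under $\pi_1^{\text{\'et}}(B)$, because this group permutes the $E_\chi$. It embeds in $\End(E)$, so it is good outside $S_m$ at the points of $\Sigma$. Write $h_N(x)$ and $o_N(x)$ for the numbers attached to $\h_N$ in Section \ref{secLV}.

By Lemma \ref{compare}, the $p$-adic comparison isomorphism carries $\h_N$ to the ideal of $\g_{\mathrm{dR}}$ defined by the same condition. So does the complex comparison isomorphism. Using the place above $p$ given by $K\subset\C\cong\Qp$, Step 2 yields
\begin{equation}\label{hbig}
\sum_NN\,h_N(x)\geq\eta m^g .
\end{equation}

\emph{Step 4: few orbits are short.}
Fix $x\in\Sigma$, a place $v\mid p$, and a Frobenius element $\sigma\in G_v$. Put $\tau=\sigma^{c!}$. Suppose that a simple ideal $j$ of some $\h_N$ has a $G_v$-orbit of size at most $c$, and that $j$ is a factor of $E_\chi$. Then $j$ is a factor of $E_{\tau^k\chi}$ for all $k$. It is not fixed, so $P(\chi,\tau^k\chi)=0$.

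Fewer than $m$ distinct $m$-th roots of unity are linearly independent over $\Q$. So, for each $k$, two monomials of $P$ take the same value at $(\chi,\tau^k\chi)$. Thus
\[
\chi(\lambda)\cdot(\tau^k\chi)(\mu)=1
\]
for one of at most $R^2$ fixed nonzero vectors $(\lambda,\mu)\in\pi_1(G)^2$. The same vector occurs for two values $0\leq k<k'\leq R^2$. If $\mu=0$, then $\chi(\lambda)=1$. Otherwise we use the relation $(\tau^{k'}\chi)(\mu)=(\tau^k\chi)(\mu)$, which is a nontrivial linear condition on $\chi$ by \eqref{frob}. Hence $\chi$ lies in a union of hyperplanes of $\mathbb F_m^g$ whose number is independent of $m$. Each $E_\chi$ has at most $\delta$ factors. Therefore
\[
\sum_NN\,o_N(x)=\sum_{v\mid p}\ \sum_{1\leq N(j)\leq m^g/2}\frac{N(j)}{\#(G_vj)}\leq[K:\Q]\frac{\delta m^g}{c}+O(m^{g-1}).
\]
Comparing with \eqref{hbig}, we find that $h_N(x)>C\,o_N(x)$ for some $N$, provided $m$ is large. The same $N$ works on a dense subset of $\Sigma$. This contradicts Proposition \ref{LV}.
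\end{proof}

\section{The birational Shafarevich conjecture in a family}\label{secshaf}

In this section, we deduce finiteness in an arbitrary family (Theorem \ref{family}) from Theorem \ref{criterion}. We begin with the precise hypotheses.

\begin{dfn}\label{nondeg}
Let $U$ be a smooth geometrically connected variety of positive dimension, and $a:U\to A$ its Albanese map to a torsor under a semi-abelian variety. Suppose that $a$ is proper and generically finite onto its image $Z$. We write $\widehat U$ for the normalization of $Z$ in the function field of $U$. Thus $U\to\widehat U$ is proper and birational.
\begin{enumerate}
\item The \emph{branch divisor} $\Delta\subset Z$ is the closure of the union of the prime divisors of $Z_{\mathrm{reg}}$ over which $\widehat U$ ramifies. We call $U$ \emph{nondegenerate} if $a$ is as above and if, over the algebraic closure, $Z$ or some component of $\Delta$ has finite stabilizer. (This amounts to being of logarithmic general type.)
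\item Suppose that $U$ is defined over $K$. It has \emph{birationally good reduction} at $v$ if, over $K_v^{\mathrm{nr}}$, there is a proper birational morphism $U'\to\widehat U$ such that $U'$ has good reduction.
\end{enumerate}
\end{dfn}

For projective $U$, these notions agree with those of the Introduction.

\begin{thm}\label{family}
Let $B$ be a scheme of finite type over $K$, and $U\to B$ a smooth quasi-projective morphism with geometrically connected fibers. Let $\Sigma$ be the set of $x\in B(K)$ such that $U_x$ is nondegenerate and has birationally good reduction outside a given finite set $S$. Then the varieties $\widehat U_x$, for $x\in\Sigma$, form finitely many isomorphism classes over $\overline K$.
\end{thm}

We first collect the facts on semi-abelian varieties which we need.

\begin{prop}\label{facts}
Let $G$ be a complex semi-abelian variety and $\mathcal K$ a bounded constructible complex on $G$.
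\begin{enumerate}
\item If $\mathcal K$ is perverse, then $H^i_c(G,\mathcal K\otimes L_\chi)=0$ for $i\neq0$ and $\chi$ in a dense open set (\cite{GL}, \cite{Kr}, \cite{LMW}). In particular, if $\mathcal K\in{}^pD^{\leq k}$, these groups vanish for $i>k$ and general $\chi$.
\item A simple perverse sheaf of Euler characteristic $0$ is, up to a shift and a twist by some $L_\chi$, pulled back from the quotient of $G$ by a nontrivial connected subgroup (\cite{LMW}).
\item The set of $\chi$ with $H^i_c(G,\mathcal K\otimes L_\chi)\neq0$ is a finite union of translates of subgroups $\Char(G/G'')$, where $G''$ is a connected algebraic subgroup (\cite{BW}, cf.\,\cite{LMW}).
\end{enumerate}
\end{prop}

\begin{lem}\label{top}
Let $G'$ be a complex semi-abelian variety and $B'$ a smooth connected variety of dimension $e$. Let $Z'$ be an irreducible variety with a morphism $(q,\pi):Z'\to G'\times B'$, and $\mathcal N$ a local system on $Z'$. Suppose that $H^i_c(\Phi,\mathcal N)=0$ for every fiber $\Phi$ of $(q,\pi)$ and every $i>\dim\Phi$. Let $\xi\in\Char(G')$ be general.
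\begin{enumerate}
\item We have $H^i_c(Z',\mathcal N\otimes L_\xi)=0$ for $i>\dim Z'+e$.
\item Suppose that this group is nonzero for $i=\dim Z'+e$. Then $Z'$ dominates $\overline{q(Z')}\times B'$, and $H^{2e}_c(\{z\}\times B',R^d(q,\pi)_!\mathcal N)\neq0$ for general $z\in q(Z')$. Here $d$ is the generic fiber dimension of $(q,\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be a general point of an irreducible subvariety $Z_1\subset G'$. Stratify $\{z\}\times B'$ by fiber dimension. A stratum of dimension $\beta$, with fibers of dimension $d'$, contributes to $H^i_c(q^{-1}(z),\mathcal N)$ only for $i\leq d'+2\beta$. Since $\dim Z_1+\beta+d'\leq\dim Z'$, this gives
\[
i\leq\dim Z'+e-\dim Z_1 .
\]
Hence $Rq_!\mathcal N\in{}^pD^{\leq\dim Z'+e}$. Equality requires $Z_1=\overline{q(Z')}$, $\beta=e$, $d'=d$, and the nonvanishing stated in assertion 2. Both assertions now follow from Proposition \ref{facts}.1.
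\end{proof}

We now set up the proof of Theorem \ref{family}. By Noetherian induction, we may assume that $B$ is smooth and geometrically connected, of dimension $e$, and that $\Sigma$ is dense. It suffices to show that the $\widehat U_b$ form finitely many classes for $b$ in some dense open subset of $B(\C)$. So we may shrink $B$ and enlarge $K$ and $S$. In particular, we may assume that $U$ is the interior of a projective good pair $(X,D)$ of relative dimension $n$, and that all fibers are nondegenerate.

Put $\Lambda=H_1(U_b,\Z)/\text{torsion}=\pi_1(A_b)$. The \emph{level $m$ cover} of $B$ is the finite \'etale cover which trivializes $\Lambda/m$. The group $H^1(\,\cdot\,,\Z/m)$ is a proper birational invariant of smooth varieties. So the fibers of this cover above $\Sigma$ are unramified outside $S$ and $m$. By Hermite--Minkowski, they split over a single number field. Hence we may replace $B$ by a geometric component of any level cover.

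The abelian varieties $\Alb(X_x)$, for $x\in\Sigma$, have good reduction outside $S$ by the N\'eron--Ogg--Shafarevich criterion. By \cite{Fa1}, the polarized abelian scheme $\Alb(X/B)$ is isotrivial. The lattice $\Lambda_{\mathrm{tor}}\subset\Lambda$ of the maximal torus is rationally spanned by the loops around the components of $D_b$. So the monodromy on both $\Lambda_{\mathrm{tor}}$ and $\Lambda/\Lambda_{\mathrm{tor}}$ is finite. After passing to level $3$, it is trivial. Let $\Lambda_1\subset\Lambda_{\mathrm{tor}}$ be the saturation of the sum of the $(\gamma-1)\Lambda$ for $\gamma\in\pi_1(B)$, and let $T\subset A_b$ be the corresponding subtorus.

Put $W=U\times_BU$. Let $G$ be the cokernel of the map $\Alb(U)\to\Alb(W)$ induced by the diagonal. We have a morphism $W\to G$ which vanishes on the diagonal. The diagonal is a section of the first projection, so $\pi_1(W)=\pi_1(U_b)\rtimes\pi_1(U)$. Hence $\pi_1(G)=\Lambda/\Lambda_1$, and $G=A_b/T$ for every $b$. Let $Z^\circ_b$ be the largest open subset of $Z_{b,\mathrm{reg}}$ over which $a$ is \'etale. After shrinking $B$, its preimages form an open subset $U^\circ\subset U$.

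Let $s\in\Char(A_b)$ have prime order $m$. Over the level $m$ cover, it extends to a character of $\pi_1(W)$ which is trivial on $\pi_1(U)$. This gives a cyclic cover $W^s\to W$, trivialized along the diagonal. Enlarging $K$, we assume that it is defined over $K$. Let $V^s\subset W^s$ be the preimage of $U^\circ\times_BU^\circ$.

\begin{lem}\label{applies}
The pair $V^s\subset W^s$, with its map to $G$, satisfies the hypothesis of Theorem \ref{criterion}.
\end{lem}

\begin{proof}
Let $m'$ be a prime and $x\in\Sigma$. Let $v\notin S$ be prime to $mm'$ and such that $G[m']$ is unramified at $v$. We work over $K_v^{\mathrm{nr}}$. The torsor $W^s_{m',x}\to U_x\times U_x$ geometrically comes from $A_x\times A_x$. So it is pulled back from a torsor $\widehat W\to\widehat U_x\times\widehat U_x$. Let $U'$ be as in Definition \ref{nondeg}.2, and let $W'\to U'\times U'$ be the pull-back of $\widehat W$.

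This torsor has abelian group of order prime to $v$. The special fiber of the square of a good model of $U'$ is irreducible. The residue of the torsor along it can be computed on the diagonal, and so it is zero. Thus the torsor extends over the interior of the model. By Abhyankar's lemma and toroidal resolution, $W'$ has good reduction.

By the decomposition theorem \cite{BBD}, the maps from $H^i_c(V^s_{m',x})$ to $H^i_c(W^s_{m',x})$ and to $IH^i_c(\widehat W)$ have the same kernel. Moreover, $IH^i_c(\widehat W)$ is a Galois subquotient of $H^i_c(W')$. Hence so is $M(m')_{\ell,x}$.
\end{proof}

The remaining arguments take place over $\C$. Choose an \'etale morphism $B_0\to B$, with $B_0$ connected and nonempty, over which the following hold:
\begin{itemize}
\item $U$ has a section, and the Albanese maps form a proper morphism $a:U\to A$ to a semi-abelian scheme over $B_0$, with image $Z$;
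\item the components $\Delta_\alpha$ of the branch divisor have irreducible fibers;
\item each irreducible summand $\rho$ of the local system $a_*\C$ on $Z^\circ$ restricts to an irreducible local system $\rho_b$ on each $Z_b^\circ$.
\end{itemize}
The last condition can be arranged because $a_*\C$ has finite monodromy. Write $r:A\to G$ and $\pi:A\to B_0$ for the projections. By the decomposition theorem, $\IC(\rho)$ is a direct summand of $Ra_*\C[n+e]$. Fix a stratification of $Z$, with open stratum $Z^\circ$, adapted to all $\IC(\rho)$. Shrinking $B_0$, we assume that $\IC(\rho)$ restricts to $\IC(\rho_b)[e]$ on each fiber.

Call $\rho$ \emph{essential} if $\IC(\rho_b)$ has nonzero Euler characteristic. By Proposition \ref{facts}.2, this holds if $Z_b$ has finite stabilizer, or if $\rho_b$ is ramified along a component of $\Delta_b$ with finite stabilizer.

We take $s$ of prime order $m$ satisfying the following conditions.
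\begin{enumerate}
\item[(a)] For all $\rho$, the groups $H^i_c(Z_b,\IC(\rho_b)\otimes L_s^{\pm1})$ vanish for $i\neq0$. For $i=0$, they are quotients of $H^n_c(Z_b^\circ,\rho_b\otimes L_s^{\pm1})$.
\item[(b)] Let $\Phi$ be any fiber of $(r,\pi)$ on any stratum. Then $H^i_c(\Phi,\mathcal H^k\IC(\rho)\otimes L_s)=0$ for all $\rho$ and $k$, and all $i>\dim\Phi$.
\item[(c)] If $\Lambda_1\neq0$, then $s|_{\Lambda_1}\neq1$.
\end{enumerate}
Such an $s$ exists for all large $m$, because each condition holds on a dense open set. For (a), use Proposition \ref{facts}.1 and the fact that the restriction of $\IC(\rho_b)$ to $Z_b\setminus Z_b^\circ$ lies in ${}^pD^{\leq-1}$. For (b), note that $\Phi$ lies in a coset of $T$, and that these embedded fibers have finitely many topological types. So Proposition \ref{facts}.1 applies to $T$.

Let $B_s\to B_0$ be the component of the level $m$ cover through the chosen base point. Over $B_s$, the character $s$ extends to a rank one local system $\cL$ on $A$ which is trivial on the zero section. Fix an essential $\rho$. Let $d$ be the generic fiber dimension of $(r,\pi)$ on $Z^\circ$, and put
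\[
\cR=R^d(r,\pi)_!(\rho\otimes\cL)\quad\text{on }G\times B_s .
\]
Let $Y_b$ be the closure of $r(Z_b)$. We regard $\cR_b=\cR|_{G\times\{b\}}$ as a local system on a dense open subset of $Y_b$.

\begin{prop}\label{constant}
There are a subvariety $Y\subset G$ and an irreducible local system $Q$ on a dense open subset of $Y$ with the following property. For general $b\in B_s$, there is $t\in G$ such that $Y_b+t=Y$ and such that $Q$ is generically a quotient of the translate of $\cR_b$ by $t$.
\end{prop}

\begin{proof}
Let $\chi\in\Char(G)$ be a general torsion character. Then (a) also holds for $s\chi$. So the complex $R\pi_!(\IC(\rho)\otimes\cL\otimes L_\chi)$ is a local system $H_\chi$ placed in degree $-e$. It is nonzero because $\rho$ is essential. By (a), it is a direct summand of the image of $H^n_c(U_b^\circ,L_{s\chi})\to H^n_c(U_b,L_{s\chi})$. Define $H'_\chi\neq0$ in the same way from $(s\chi)^{-1}$.

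The cover $W^s$ trivializes $\cL^{-1}\boxtimes\cL$. By the K\"unneth formula, $H'_\chi\otimes H_\chi$ is a direct summand of the local system $M_\chi$ attached to $V^s\subset W^s$ and $i=2n$. By Lemma \ref{applies} and Theorem \ref{criterion}, the semisimplifications $H_\chi^{\mathrm{ss}}$ have finitely many factors in total.

We claim that, on a fixed finite \'etale cover $B'$ of $B_s$, the constituents of the $H_\chi$ have finitely many projectivizations. On a fixed cover, the monodromy acts on each monodromy algebra by inner automorphisms. The Zariski closure of the monodromy group of $H_\chi^{\mathrm{ss}}$ is then the product of its semisimple identity component and a finite group centralizing it. By Jordan's theorem, this finite group is abelian on a further fixed cover. It then acts by scalars on each constituent. So the projectivization of a constituent is an irreducible projective representation, of bounded dimension, of the product of the adjoint groups of the factors. This proves the claim.

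Consequently there is a local system $\cV$ on $B'$ such that, for a dense set of $\chi$, the local system $H_\chi\otimes\cV\otimes L_\nu$ has a trivial quotient for some $\nu\in\Char(\Alb(B'))$. (We absorb in $\cV$ the finitely many characters of the torsion of $H_1(B',\Z)$.) Its group $H^{2e}_c$ is nonzero. Thus
\[
H^e_c(Z_{B'},\IC(\rho)\otimes\cL\otimes\cV\otimes L_\chi\otimes L_\nu)\neq0 .
\]
Push forward to $G\times\Alb(B')$ and apply Proposition \ref{facts}.3. One component of the nonvanishing locus dominates $\Char(G)$. It is a translate of $\Char(G')$, where $G'$ is a quotient of $G\times\Alb(B')$ such that the induced map $\iota:G\to G'$ has finite kernel. After twisting $\cV$, we obtain
\[
H^e_c(Z_{B'},\IC(\rho)\otimes\cL\otimes\cV\otimes q^*L_\xi)\neq0\quad\text{for all }\xi\in\Char(G').
\]
Here $q=\iota\circ r+t'\circ\pi$ for a morphism $t':B'\to G'$.

By excision, there are an irreducible component $Z'$ of a stratum and an integer $k$ such that, for general $\xi$,
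\[
H^{e-k}_c(Z',\mathcal H^k\IC(\rho)\otimes\cL\otimes\cV\otimes q^*L_\xi)\neq0 .
\]
Each fiber of $(q,\pi)$ is a finite disjoint union of fibers of $(r,\pi)$. So Lemma \ref{top} applies by (b), and it gives $k\geq-\dim Z'$. The support condition for $\IC(\rho)$ forces $Z'=Z^\circ_{B'}$ and $k=-\dim Z'$. Hence Lemma \ref{top}.2 applies.

It shows, first, that $\iota(Y_b)+t'(b)$ is independent of the general point $b$. So $t'$ takes values in a coset of $\iota(G)$. Subtracting a constant and replacing $B'$ by a finite cover, we may write $t'=\iota\circ t$ with $t:B'\to G$. Then $Y_b+t(b)$ is a component of a fixed closed set. Hence it equals a fixed $Y$ for general $b$.

Let $\cR'$ be the translate of $\cR$ by $t$. Lemma \ref{top}.2 also shows that $\cR'\otimes\cV$ has nonzero coinvariants on a dense open subset of $\{y\}\times B'$, for general $y\in Y$. These coinvariants form a local system $Q'$ on a dense open subset of $Y$. Generically on $Y\times B'$, the sheaf $\cR'\otimes\cV$ surjects onto the pull-back of $Q'$. Any irreducible quotient $Q$ of $Q'$ has the required property.
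\end{proof}

The next lemma shows that the Albanese variety does not vary.

\begin{lem}\label{Tzero}
The torus $T$ is trivial.
\end{lem}

\begin{proof}
Suppose that $\Lambda_1\neq0$. An essential $\rho$ exists because $U_b$ is nondegenerate. For every large prime $m$, choose $s$ as above. Fix a very general $b\in B_0$. Then Proposition \ref{constant} applies to all points of $B_s$ above $b$, for all these $s$.

The map $\gamma\mapsto\gamma-1$ is a homomorphism from $\pi_1(B_0)$ to $\mathrm{Hom}(\Lambda/\Lambda_1,\Lambda_1)$, and the images of the maps $\gamma-1$ span a subgroup of finite index in $\Lambda_1$. So the monodromy orbit of $s$ is $s\Theta$ for a subgroup $\Theta\subset\Char(G)[m]$. By (c), $\Theta$ is nontrivial for large $m$. At the points of $B_s$ above $b$, the sheaf $\cR$ restricts to the local systems $\cR_b\otimes L_\theta$ with $\theta\in\Theta$.

The rank of $\cR_b$ is bounded independently of $m$, and $\cR_b$ is lisse on a dense open subset of $Y_b$ which is independent of $m$. Each $\cR_b\otimes L_\theta$ has a translate of $Q$ as a constituent. Since $\#\Theta\geq m$, two values of $\theta$ involve the same constituent $R$ of $\cR_b$ when $m$ is large. Hence
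\[
\tau^*R\cong R\otimes L_\theta
\]
for some $\theta$ of order $m$ and some translation $\tau$ preserving $Y_b$.

Let $\Delta'\subset Y_{b,\mathrm{reg}}$ be the ramification divisor of $\det R$. Then $\tau$ lies in the stabilizer of the pair $(Y_b,\Delta')$. There are finitely many possibilities for $\Delta'$. So there is an integer $\kappa\geq1$, independent of $m$, such that $\tau^\kappa$ lies in the identity component of this stabilizer. Then $\tau^\kappa$ fixes the isomorphism class of $\det R$. It follows that $L_\theta^{\kappa\operatorname{rank}R}$ is trivial on a dense open subset of $Y_b$, and hence on a dense open subset of $U_b$. Since $\pi_1(U_b)\to\pi_1(G)$ is surjective, $m$ divides $\kappa\operatorname{rank}R$. This is impossible for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
By Lemma \ref{Tzero}, we have $A_b=G$, $Y_b=Z_b$, and $\cR_b=\rho_b\otimes L_s$. The last local system is irreducible. So Proposition \ref{constant} gives the following:
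\begin{enumerate}
\item[$(*)$] For each essential $\rho$, the pair formed by $Z_b$ and the ramification divisor of $\rho_b$ is a translate of a fixed pair, for general $b$.
\end{enumerate}
We claim that the pairs $(Z_b,\Delta_b)$, for general $b$, form finitely many translation classes. If $Z_b$ has finite stabilizer, then every $\rho$ is essential, and the claim follows from $(*)$.

Otherwise some component $\Delta_{\alpha,b}$ has finite stabilizer. Let $\Delta_{\beta,b}$ be any component. Let $\Xi$ be a fiber of the connected cover $U_b^\circ\to Z_b^\circ$. Let $N_\alpha$ and $N_\beta$ be the normal subgroups of its monodromy group generated by the inertia along the two components. All orbits of $N_\alpha$ on $\Xi$ have the same size, which is at least $2$, and the same holds for $N_\beta$. So the subspaces $\C[\Xi]^{N_\alpha}$ and $\C[\Xi]^{N_\beta}$ have dimension at most $\#\Xi/2$. Both contain the constants, so their sum is a proper subspace. They are sums of isotypic components. Hence some $\rho_b$ is ramified along both $\Delta_{\alpha,b}$ and $\Delta_{\beta,b}$.

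This $\rho$ is essential. By $(*)$, the triples $(Z_b,\Delta_{\alpha,b},\Delta_{\beta,b})$ form finitely many translation classes. Since $\beta$ is arbitrary and $\Delta_{\alpha,b}$ has finite stabilizer, the claim follows.

By purity of the branch locus, $\widehat U_b$ is the normalization of $Z_b$ in an \'etale cover of $Z_{b,\mathrm{reg}}\setminus\Delta_b$, whose degree is independent of $b$. A complex variety has finitely many \'etale covers of a given degree. Hence the $\widehat U_b$, for general $b$, form finitely many isomorphism classes.
\end{proof}

\section{Varieties of bounded volume and marked varieties}\label{secapp}

In this section, we deduce Theorem \ref{intromain} from Theorem \ref{family}. We then give an application in which no assumption is made on the underlying projective variety. We first pass from $\overline K$ to $K$.

\begin{lem}\label{twists}
Let $U$ be a nondegenerate variety of logarithmic general type over $K$. Consider the varieties $U_1$ over $K$ as in Definition \ref{nondeg} which have birationally good reduction outside $S$ and satisfy $\widehat U_1\cong\widehat U$ over $\overline K$. Then the $\widehat U_1$ form finitely many $K$-isomorphism classes.
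\end{lem}

\begin{proof}
The group $\Aut(\widehat U_{\overline K})$ is finite. Enlarge $S$ so that this group is unramified outside $S$, so that $U$ has a good model outside $S$, and so that the group acts faithfully on the function fields of the geometric special fibers.

Let $v\notin S$, and let $g:\widehat U_1\to\widehat U$ be an isomorphism over a finite Galois extension $L$ of $K_v^{\mathrm{nr}}$. It identifies the logarithmic pluricanonical forms on the generic fibers of the two good models. A good pair together with its special fiber is log canonical. Hence a form is integral on one model if and only if it is integral on the other. Every rational function is a ratio of two such forms. So $g$ identifies the valuations defined by the two special fibers.

Each $\sigma\in\mathrm{Gal}(L/K_v^{\mathrm{nr}})$ acts trivially on the residue fields of both valuations. Hence so does the automorphism $\sigma(g)g^{-1}$, which is therefore the identity. Thus the finite \'etale $K$-scheme of isomorphisms between $\widehat U_1$ and $\widehat U$ is unramified outside $S$. The lemma follows from Hermite--Minkowski.
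\end{proof}

\begin{proof}[Proof of Theorem \ref{intromain}]
By \cite{HM} and \cite{Ta}, there is an integer $k$, depending only on $n$, such that the $k$-th pluricanonical map of every $n$-fold of general type is birational. For the varieties in question, the image is defined over $K$ and has degree at most $k^nN$. So it defines a $K$-point of one of finitely many Hilbert schemes. Stratifying these schemes and resolving the generic fibers, we obtain a smooth projective family over a $K$-scheme of finite type such that each of our varieties is $K$-birational to a fiber. Both hypotheses are birational invariants. We conclude by Theorem \ref{family} and Lemma \ref{twists}.
\end{proof}

\begin{cor}\label{marked}
Let $n$ and $N$ be positive integers. Consider tuples $(X,D_0,\dots,D_n)$ over $K$ satisfying the following conditions:
\begin{itemize}
\item $X$ is a smooth projective geometrically connected $n$-fold;
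\item the $D_i$ are smooth ample divisors with numerically proportional classes, and $D=\sum_iD_i$ has simple normal crossings;
\item $K_X+D$ is ample, and $(K_X+D)^n=N$;
\item $X\setminus D$ has good reduction outside $S$.
\end{itemize}
There are only finitely many such tuples up to $K$-isomorphism.
\end{cor}

\begin{rem}
The ampleness of $K_X+D$ excludes only $\mathbb P^n$ with $n+1$ hyperplanes. Indeed, if it fails, then $X$ has an extremal ray of length $n+1$ (cf.\,\cite{CMS}).
\end{rem}

\begin{proof}
These pairs form a bounded family by \cite{HMX}. The variety $U=X\setminus D$ determines $(X,D)$, which is its log canonical model. By Theorem \ref{family} and Lemma \ref{twists}, it suffices to show that $a$ is finite and that $U$ is nondegenerate. This is clear for $n=1$. So let $n\geq2$, and work over $\C$.

The $D_i$ are connected. By the Gysin sequence, the loops $\mu_i$ around them span $\Lambda_{\mathrm{tor}}\otimes\Q$ with a single relation $\sum_ic_i\mu_i=0$, in which all $c_i$ are positive. Consider the valuation map $A(\C((t)))\to\Lambda_{\mathrm{tor}}$, whose kernel is $A(\C[[t]])$. It sends an arc in $X$ which meets $D_i$ with multiplicity $m_i$ to $\sum_im_i\mu_i$. At most $n$ of the $m_i$ are nonzero. So the valuation vanishes only for arcs centered in $U$. Hence $a$ is proper. It is finite because $U$ is affine.

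If $\Delta$ is empty, then an isogenous cover of the connected stabilizer of $Z$ acts on $U$. This group is trivial because $U$ is of logarithmic general type. So we may assume that $\Delta$ has a component $\Delta_0$. Let $R\subset U$ be a ramified prime divisor above it, and $\overline R$ its closure in $X$.

At a point where $n$ of the $D_i$ meet, the invariant forms on $A$ generate $\Omega^1_X(\log D)$, as their residues show. So $a$ is unramified near these points, and $\overline R$ avoids them. Let $I\subset\{0,\dots,n\}$ have $n-1$ elements. By ampleness, every component of the curve $\bigcap_{i\in I}D_i$ contains such a point, and this curve meets $\overline R$. Hence it meets $\overline R$ in a nonempty finite set. At a point of this set, the equations of the $D_i$ for $i\in I$ form a system of parameters on $\overline R$.

Let $\mathcal T\subset\Lambda_{\mathrm{tor}}\otimes\Q$ be the set of valuations of Puiseux series points of $\Delta_0$. By the last paragraph, $\mathcal T$ contains the relative interior of the cone $\sigma_I$ spanned by the $\mu_i$ with $i\in I$, for each $I$. It is also contained in the union of these cones.

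Suppose that $\Delta_0$ has infinite stabilizer. Since $\Delta_0$ is affine, the stabilizer contains a one-dimensional torus, with cocharacter $\lambda\neq0$. Then $\mathcal T$ is invariant under translation by $\Q\lambda$. Looking near a general point of $\sigma_I$, we see that $\lambda$ lies in the span of $\sigma_I$, for every $I$. These spans intersect in $0$, which is a contradiction. Hence $U$ is nondegenerate.
\end{proof}

\end{document}
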